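\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\comp}{comp}

\title{Expanders Meet Frobenius:\\ Easy Instances of Noisy $k$-XOR with Linear-Size Expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
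The noisy $k$-XOR problem asks to tell $y=Ax+e$ from a uniform vector, where $A\in\F_2^{M\times N}$ has $k$ ones in each row and $e$ is sparse noise. B{\l}asiok, Lou, Rosen and Sudan showed that the problem can be easy even when $A$ is a lossless expander, with quasi-polynomial $M$ and polylogarithmic $k$. Hair and Sahai then gave a randomized construction with polynomial $M$ and large constant $k$. In both works expansion is guaranteed only for sets of at most $N^{1-\Omega(1)}$ constraints.

We construct explicit graphs of constant arity with $M=O(N)$, in which all sets of up to $\Omega(N)$ constraints expand losslessly, and on which noisy $k$-XOR is solvable in polynomial time at a constant noise rate. We also give a randomized construction for every $k\ge3$ and every density, whose expansion matches the standard bound for a random graph up to an arbitrarily small loss. This covers $3$-XOR with $M=O(N)$ and optimal expansion, and the whole range $M\le N^{k/2-\Omega(1)}$. All results are unconditional and allow adversarial errors. The noise rate is a much smaller constant than in the two earlier works.

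The main ingredient is a constant-rate code on $\SL_6$ whose words have low degree on the cosets of many subgroups of constant size. We obtain its words from the power series solution of a Frobenius equation.
\end{abstract}

\section{Introduction}

Sparse linear equations with noise are a basic source of average-case hardness. The known lower bounds for them use little more than the expansion of the constraint graph, and for a long time expansion was thought to suffice for hardness. Two recent papers \cite{BLRS26,HS26} disproved this for graphs with many constraints and large arity.

The setting in which the question arose \cite{Ale03} was left open: three variables per equation and linearly many equations. There, sets of linear size can expand, and Sum-of-Squares needs exponential time. We show that expansion does not imply hardness in this setting either.

\subsection{The Noisy $k$-XOR Problem}

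A \emph{constraint graph} $H$ is a simple bipartite graph with $M$ constraints on the left and $N$ variables on the right. We write $\Gamma(\cdot)$ for neighborhoods and $A_H\in\F_2^{M\times N}$ for the adjacency matrix. The graph has \emph{arity} $k$ if it is $k$-left-regular.

\begin{definition}
The $\eta$-noisy $k$-XOR problem on $H$ is to distinguish a uniform $y\in\F_2^M$ from $y=A_Hx+e$, where $x\in\F_2^N$ is uniform and $e$ has independent $\mathsf{Ber}(\eta)$ entries.
\end{definition}

Our algorithms have a worst-case guarantee on the planted side.

\begin{definition}
An \emph{$\eta$-test} for $H$ is a deterministic $\poly(M)$-time algorithm that accepts $A_Hx+e$ for all $x$ and all $e$ with $\wt(e)\le\eta M$, and accepts a uniform vector with probability at most $\exp(-\eta M/6)$.
\end{definition}

For constant $\eta$, such a test solves the noisy problem with advantage $1-\exp(-\Omega(M))$ at every noise rate bounded away from $\eta$ from below.

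\subsection{Expansion as a Source of Hardness}

A graph of arity $k$ is \emph{$(T,\alpha)$-expanding} if $|\Gamma(S)|\ge\alpha k|S|$ for every set $S$ of at most $T$ constraints. For constant $\alpha>1/2$ this makes the planted distribution $T$-wise independent, and it forces Sum-of-Squares to use degree $\Omega(T)$ \cite{Gri01,Sch08,Bar14}. Alekhnovich \cite{Ale03} and Barak \cite{Bar14} suggested that it also implies hardness for all efficient algorithms.

B{\l}asiok, Lou, Rosen and Sudan \cite{BLRS26} gave explicit $(N^{1-\alpha},1-o(1))$-expanding graphs with $M=2^{\Theta(\log^2N)}$ and polylogarithmic arity that are easy at noise rate $1/3$. Assuming a conjecture on Reed--Muller codes, they reduced $M$ to a polynomial, at noise rate $N^{-c}$. The strongest result we know is due to Hair and Sahai \cite[Theorem 1.1]{HS26}. They sample $(N^{1-\eps},1-\eps)$-expanding graphs with $k=O(\eps^{-6})$ and $M=N^{O_\eps(1)}$, with a test that tolerates a $1/2-\eps$ fraction of arbitrary errors.

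In these results $T\le M^{1-\Omega(1)}$ and the arity is large. They are consistent with the hardness of all graphs with $T=\Omega(M)$, and with the hardness of all good expanders of arity three.

\subsection{Our Results}

We rule out both possibilities. Throughout, $\eta_0:=2^{-212}$, and a family is \emph{explicit} if its graphs and tests can be built deterministically in time $\poly(M)$.

\begin{mainthm}\label{main:linear}
For all constants $\eps>0$ and $C>1$ there are constants $k$ and $\delta>0$ and an explicit infinite family of graphs of arity $k$, with $M\ge CN$, that are $(\delta M,1-\eps)$-expanding and have an $\eta_0$-test.
\end{mainthm}

The expansion forces $N=\Theta(M)$, so both $M$ and $T$ have the best possible order. The noise rate does not depend on $\eps$ or $C$. Our second theorem allows any arity and any density.

\begin{mainthm}\label{main:all}
For all $k\ge3$ and $\eps>0$ there is $\eta>0$, and for every $b\in(0,k)$ there is $\delta>0$, such that the following holds. Given $N\le M$, put
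\[
T:=\delta N\,(N/M)^{1/b}.
\]
A randomized $\poly(M)$-time algorithm outputs, with probability $1-o(1)$ as $T\to\infty$, a graph of arity $k$ with $M$ constraints and $N$ variables, and an $\eta$-test for it, such that
\[
|\Gamma(S)|\ge(k-1-b-\eps)|S|\qquad\text{whenever }|S|\le T.
\]
\end{mainthm}

For a uniformly random graph, the usual union bound gives the factor $k-1-b$ for the same $T$, up to the value of $\delta$.

\begin{corollary}
The following have $\eta$-tests for some constant $\eta>0$.
\begin{enumerate}
\item For every $C>1$ and $\eps>0$, a family of $(\Omega(N),2/3-\eps)$-expanding graphs of arity $3$ with $M=\lceil CN\rceil$.
\item For every $k\ge3$ and $1<c<k/2$, a family of $(N^{\Omega(1)},1/2+\Omega(1))$-expanding graphs of arity $k$ with $M=\lceil N^c\rceil$.
\end{enumerate}
\end{corollary}
\begin{proof}
For the first item take $b=\eps$. For the second take $c-1<b<b+\eps<k/2-1$.
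\end{proof}

The constant $2/3$ is optimal, since a connected set of $s$ constraints of arity three has at most $2s+1$ neighbors. Finally, we prove the conclusion of the conditional theorem of \cite{BLRS26} with no conjecture, and with constant noise in place of $N^{-c}$.

\begin{mainthm}\label{main:poly}
For all constants $c>1$ and $\alpha\in(0,1)$ there is an explicit infinite family of graphs with $N=\lceil M^{1/c}\rceil$ and arity $(\log N)^{O(1/\alpha)}$ that are $(N^{1-\alpha},1-o(1))$-expanding and have an $\eta_0$-test.
\end{mainthm}

We do not improve the noise rate. Our constants, which we have not optimized, are far below the $1/3$ of \cite{BLRS26} and the $1/2-\eps$ of \cite{HS26}, and we leave open whether such rates are possible when $T=\Omega(M)$. Like the test of \cite{HS26}, ours does not recover $x$. Nothing here affects the conjectured hardness of random graphs.

\subsection{Our Techniques}

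The distinguisher is the rank test of Hair and Sahai \cite{HS26}, which is related to decoding by error-locating pairs \cite{Pel92}. We also follow them in letting variables be lines, over which low-degree polynomials sum to zero. Our contribution is a geometry in which the lines have \emph{constant} size, sets of linear size expand, and the functions of low degree on every line still form a code of constant rate.

The constraints are the elements of $\SL_6$ over a large field, and the lines are cosets of small unipotent subgroups. The group is modeled on the coset complexes of Kaufman and Oppenheim \cite{KO18}. We prove expansion by the method of angles between fixed subspaces \cite{DJ02,EJ10,Kas11}.

The rate bound uses Lang's equation \cite{Lan56} and a coefficient extraction that is the Cartier operator \cite{Car57} in coordinates. It was suggested by the rational curves in the supersingular locus of a Hilbert modular surface \cite{BG99}, and by the use of Frobenius to produce sections of adjoint bundles, as in \cite{Kee08}. The proof itself needs only power series and linear algebra.

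\subsection{Related Work on Expansion and Multiplicative Codes}

Oliveira, Santhanam and Tell \cite{OST19} gave an earlier failure of expansion-based security, for Goldreich's generator with long stretch.

The code we need is a Tanner code with Reed--Solomon local codes of rate about $1/2$ or less, a range in which counting equations gives no bound on the dimension. Such codes have been studied for their multiplication property. Dinur, Liu and Zhang \cite{DLZ23} defined them on coset complexes. Kopparty and Tamo \cite{KT26} obtained constant rate with local codes of polynomial length. Recent work on quantum and locally testable codes constructs multiplicative codes with small checks \cite{GTZ26,LLHL26,TZ26,MLTC26}; the last of these gives good codes from coset complexes over matrix algebras. Frobenius twists are used to obtain positive rate in \cite{GJ26}.

We therefore claim no priority for the existence of good LDPC codes with a multiplication property. We need the lines to form a lossless expander, at a rate that does not depend on the expansion loss. We prove this from scratch, and use none of these papers.

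\section{Technical Overview}

Suppose $\cC$ is a code, indexed by the constraints, in which any two words are orthogonal on the neighborhood of each variable. Then the bilinear form $(a,a')\mapsto\sum_vy_va_va'_v$ on $\cC$ vanishes when $y=A_Hx$. Each error changes its rank by at most one, while a random $y$ gives rank $\Omega(\dim\cC)$. So it is enough to find an expander that carries such a code of constant rate.

Let $p$ be a large constant power of two and $Q=p^3$. Our lines are the curves
\[
\zeta\longmapsto g\,(1+\zeta X_0+\zeta^pX_1+\zeta^{p^2}X_2),\qquad\zeta\in\F_Q,
\]
in a matrix group $G$, where $X_j$ lies in a fixed space $V_j$ of matrices. The spaces have total dimension $d$, which depends on neither $|G|$ nor $p$. Along such a curve, the matrix entries have degree only $Q/p$. Polynomials of low degree in the entries are thus codewords, but there are too few of them.

To get more, we attach to each $g\in G$ a power series $g\varphi(w)$ in $d$ variables, where $\varphi$ solves a Frobenius equation. We substitute it into a polynomial of very high degree, about $dD$, and extract the coefficient of $(w_1\cdots w_d)^{D-1}$. Along a line, this coefficient is a polynomial in $\zeta^D$. Since $\zeta^D=\zeta$ on $\F_Q$, its degree is divided by $D$. A pairing argument shows that these words span a space of dimension $|G|/(4^dd!)$.

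This gives a base graph of huge constant arity whose expansion loss is an arbitrarily small power of $1/Q$. The code survives merging variables, splitting constraints and taking covers. These three operations give all the main theorems.

\section{Preliminaries}

We use three standard facts.

\begin{fact}\label{fact:sum}
If $f\in\F_Q[z]$ has degree less than $Q-1$, then $\sum_{\zeta\in\F_Q}f(\zeta)=0$.
\end{fact}

\begin{fact}\label{fact:gram}
If $P_1,\dots,P_n$ are orthogonal projections with $\|P_iP_j\|\le\mu$ for $i\ne j$, then $\|\sum_iP_i\|\le1+(n-1)\mu$.
\end{fact}

Indeed, $\sum_iP_i$ has the same norm as the block matrix $(P_iP_j)_{i,j}$.

\begin{fact}\label{fact:connected}
In a graph of maximum degree $\Delta$, each vertex lies in at most $(e\Delta)^s$ connected sets of size $s$. They can be listed in time $\Delta^{O(s)}$ times a polynomial in the size of the graph.
\end{fact}

A set $S$ of constraints is \emph{connected} if the graph induced on $S\cup\Gamma(S)$ is connected. We write $\comp(S)$ for the number of components of that graph.

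For Main Theorems \ref{main:linear} and \ref{main:poly} we need two known families of expanders. Repeated edges in them can be redirected to unused neighbors without harming expansion, so we take them to be simple.

\begin{theorem}[\cite{CRVW02}]\label{thm:crvw}
For all $\eps,\beta>0$ there are $k'$ and $\delta'>0$ such that, for all large $n$, one can construct in time $\poly(n)$ a $(\delta'n,1-\eps)$-expanding graph of left degree $k'$ with $n$ left vertices and at most $\beta n$ right vertices.
\end{theorem}

\begin{theorem}[\cite{GUV09}]\label{thm:guv}
Fix $\alpha\in(0,1)$. For all $2\le T\le n$ and $\eps>0$ there is an explicit $(T,1-\eps)$-expanding graph with $n$ left vertices, left degree $k'=O((\log n)(\log T)/\eps)^{1+1/\alpha}$, and at most $k'^2T^{1+\alpha}$ right vertices.
\end{theorem}

\section{Our Counterexample}

We first name the structure that makes a graph easy. We then construct it on a general group, and choose a group for which the graph expands.

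\subsection{Graphs with a Test Code}

\begin{definition}
A \emph{test code} for $H$ is a subspace $\cC\subseteq\F_Q^M$, where $Q$ is a power of two, such that
\[
\sum_{v\in\Gamma(x)}a_va'_v=0\qquad\text{for all }a,a'\in\cC\text{ and all variables }x.
\]
\end{definition}

The next lemma is immediate from the definition.

\begin{lemma}\label{lem:ops}
Let $\cC$ be a test code for $H$.
\begin{enumerate}
\item If $H'$ has the same constraints, and the neighborhood of each of its variables is a disjoint union of neighborhoods of variables of $H$, then $\cC$ is a test code for $H'$.
\item Let $\pi$ map the constraints of $H'$ onto those of $H$. If $\pi$ maps the neighborhood of each variable of $H'$ bijectively onto the neighborhood of a variable of $H$, then $\{a\circ\pi:a\in\cC\}$ is a test code for $H'$ of the same dimension.
\item If a set $B$ of constraints is deleted, the words of $\cC$ that vanish on $B$ give a test code of dimension at least $\dim\cC-|B|$. If constraints are added, extending by zero gives a test code of dimension $\dim\cC$.
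\end{enumerate}
\end{lemma}

\subsection{Low-Degree Codes from a Frobenius Equation}

Let $p$ be a power of two, let $Q=p^3$, and let $\Lambda$ be a finite associative $\F_Q$-algebra with unit. Let $V_0,V_1,V_2\subseteq\Lambda$ be $\F_Q$-subspaces with $V_jV_j=0$ for each $j$, whose dimensions add up to $d\ge1$. Call $X\in V_0\times V_1\times V_2$ \emph{null} if $X_iX_j=0$ for all $i,j$, and in that case put
\[
c_X(\zeta):=1+\zeta X_0+\zeta^pX_1+\zeta^{p^2}X_2\qquad(\zeta\in\F_Q).
\]

\begin{theorem}\label{thm:rate}
Suppose $p\ge20d$, and let $G\le\Lambda^\times$ be a subgroup containing every $c_X(\zeta)$. Let $\cC$ consist of the functions $a:G\to\F_Q$ such that, for each $g\in G$ and each null $X$, the map $\zeta\mapsto a(g\,c_X(\zeta))$ is given by a polynomial of degree less than $(Q-1)/2$. Then
\[
\dim\cC\ge\frac{|G|}{4^d\,d!}.
\]
\end{theorem}

The rest of this subsection proves the theorem. Let $\K$ be the algebraic closure of $\F_Q$. The code is defined by linear equations over $\F_Q$, so it suffices to bound the dimension of the corresponding space $\cC_\K$ of $\K$-valued functions. We use characteristic two throughout.

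\paragraph{The Frobenius map.}
All tensor products are over $\F_p$. For a commutative $\F_p$-algebra $R$, let $F$ be the ring endomorphism of $\Lambda\otimes R$ given by $F(\xi\otimes r)=\xi\otimes r^p$. It fixes $\Lambda=\Lambda\otimes1$. From now on, scalars act through the second factor.

The algebra $\F_Q\otimes\F_Q\cong\F_Q^3$ has orthogonal idempotents $e_0,e_1,e_2$ with sum $1$, characterized by $(1\otimes\zeta)e_j=(\zeta^{p^j}\otimes1)e_j$ for $\zeta\in\F_Q$. They are central in $\Lambda\otimes\F_Q$, and $F$ permutes them cyclically. Put
\[
W:=\Big\{\sum_je_j(X_j\otimes1):X_j\in V_j\Big\}\subseteq\Lambda\otimes\F_Q.
\]
This is an $\F_Q$-subspace of dimension $d$. We have $W\cdot W=0$, because $e_ie_j=0$ for $i\ne j$ and $V_jV_j=0$. Fix a basis $E_1,\dots,E_d$ of $W$, take indeterminates $w=(w_1,\dots,w_d)$, and put $\omega:=\sum_iw_iE_i$.

Suppose $R$ is a power series ring, $\mathfrak m$ is the ideal generated by its variables, and $y\in\Lambda\otimes R$ is $1$ modulo $\mathfrak m$. Then the equation
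\begin{equation}\label{eq:lang}
h=F(h)\,y,\qquad h\equiv1\pmod{\mathfrak m},
\end{equation}
has exactly one solution. The product $h=\cdots F^2(y)F(y)\,y$ converges and is a solution. If the difference of two solutions vanishes modulo $\mathfrak m^n$, then the equation shows that it vanishes modulo $\mathfrak m^{pn}$, so it is zero.

Let $\varphi(w)\in\Lambda\otimes\K[[w]]$ be the solution for $y=1+\omega$. It equals $1+\omega$ plus terms of degree at least two.

Say that a series $\sum_\alpha b_\alpha(z)w^\alpha$, with coefficients in $\K[z]$ or in $\Lambda\otimes\K[z]$, has \emph{excess at most $E$} if $\deg b_\alpha\le2p^2|\alpha|+E$ for all $\alpha$. Bounds on the excess add under multiplication, and $F$ preserves excess at most $0$.

\begin{lemma}\label{lem:curve}
For each null $X$ there are $\mathbf u\in\F_Q^d$ and $\psi\in\Lambda\otimes\K[z][[w]]$, of excess at most $p^2$, such that
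\begin{enumerate}
\item $\psi(z,w)=\varphi\big((z^Q-z)\mathbf u+w\big)$ in $\Lambda\otimes\K[[z,w]]$;
\item $\psi(\zeta,w)=c_X(\zeta)\,\varphi(w)$ for every $\zeta\in\F_Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $u=\sum_je_j(X_j\otimes1)\in W$, and let $\mathbf u$ be its coordinate vector. Since $X$ is null, $F^i(u)F^j(u)=0$ for all $i,j$. Also $F^3(u)=u$. Hence
\[
c(z):=1+zu+z^pF(u)+z^{p^2}F^2(u)
\]
satisfies
\[
c^2=1,\qquad c=F(c)\big(1+(z^Q-z)u\big).
\]
For $\zeta\in\F_Q$ we have $\zeta u=\sum_je_j(\zeta^{p^j}X_j\otimes1)$ and $e_j+F(e_j)+F^2(e_j)=1$. Therefore $c(\zeta)=1+\sum_{i=0}^2F^i(\zeta u)=c_X(\zeta)$.

Let $y=1+c\,\omega\,c$, which has excess at most $0$. The product $h=\cdots F^2(y)F(y)\,y$ converges in $\Lambda\otimes\K[z][[w]]$ and also has excess at most $0$. So $\psi:=hc$ has excess at most $p^2$. Using $u\omega=0$ and $c^2=1$,
\begin{align*}
F(\psi)\big(1+(z^Q-z)u+\omega\big)
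&=F(h)F(c)\big(1+(z^Q-z)u\big)(1+\omega)\\
&=F(h)\,c\,(1+\omega)=F(h)\,y\,c=\psi.
\end{align*}
Both sides of the first claim thus solve \eqref{eq:lang} over $\K[[z,w]]$ with right factor $1+(z^Q-z)u+\omega$, so they are equal.

Each coefficient of $\psi$ is a polynomial in $z$, so we may substitute $z=\zeta$ in the last display. This gives $\psi(\zeta,w)=F(\psi(\zeta,w))(1+\omega)$. The constant term $\psi(\zeta,0)=c_X(\zeta)$ is fixed by $F$. Hence $c_X(\zeta)^{-1}\psi(\zeta,w)$ solves the equation that defines $\varphi$, which proves the second claim.
\end{proof}

\paragraph{The codewords.}
A \emph{polynomial on $\Lambda$} will mean a polynomial over $\K$ in the coordinates with respect to a fixed $\F_p$-basis of $\Lambda$. It can be evaluated on $\Lambda\otimes R$ for any commutative $\K$-algebra $R$. Let $D\ge|G|$ be a power of $Q$, and let $\tau(P)$ denote the coefficient of $(w_1\cdots w_d)^{D-1}$ in a series $P$. For a polynomial $f$ on $\Lambda$ and a multi-index $\beta$, define
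\[
a_{f,\beta}(g):=\tau\big(w^\beta f(g\varphi(w))\big)\qquad(g\in G).
\]

\begin{lemma}\label{lem:words}
If $\deg f\le(d+1)D$ and $|\beta|\le D/4$, then $a_{f,\beta}\in\cC_\K$.
\end{lemma}
\begin{proof}
Fix $g$ and a null $X$, take $\mathbf u$ and $\psi$ from Lemma~\ref{lem:curve}, and set
\[
B(z):=\tau\Big(\big((z^Q-z)\mathbf u+w\big)^\beta f\big(g\psi(z,w)\big)\Big).
\]
The series inside has excess at most $Q|\beta|+p^2\deg f$. So $B$ is a polynomial, and
\[
\deg B\le2p^2d(D-1)+Q|\beta|+p^2\deg f\le D\Big(\frac Q4+(3d+1)p^2\Big)\le0.45\,QD.
\]
By the second part of Lemma~\ref{lem:curve}, $B(\zeta)=a_{f,\beta}(g\,c_X(\zeta))$ for $\zeta\in\F_Q$.

By the first part, $B(z)=\tau(P(x+w))$ as a power series in $z$, where $P(w)=w^\beta f(g\varphi(w))$ and $x=(z^Q-z)\mathbf u$. For a single monomial,
\[
\tau\big((x+w)^\alpha\big)=\prod_i\binom{\alpha_i}{D-1}x_i^{\alpha_i-D+1}.
\]
By Lucas's theorem this vanishes unless every $\alpha_i$ is $D-1$ modulo $D$. In that case it is a product of powers of the $x_i^D$, which lie in $\K[z^D]$. So only exponents divisible by $D$ occur in $B$, and $B(z)=\widetilde B(z^D)$ with $\deg\widetilde B\le0.45\,Q<(Q-1)/2$. Finally $\zeta^D=\zeta$ on $\F_Q$, so $a_{f,\beta}(g\,c_X(\zeta))=\widetilde B(\zeta)$.
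\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
For each $g\in G$ choose a polynomial $f_g$ on $\Lambda$, of degree at most $|G|\le D$, that is $1$ at $g$ and $0$ on the rest of $G$. Since $\K$ is infinite and $G$ is finite, there are linear forms $\ell_1,\dots,\ell_d$ on $\Lambda\otimes\K$ that are linearly independent on the $\K$-span of $gW$ for every $g\in G$.

Let $\mathcal B=\{\beta\in\mathbb N^d:|\beta|\le D/4\}$ and $\mathcal A=\{0,\dots,D-1\}^d$. By Lemma~\ref{lem:words} we have a linear map
\[
\Theta:\K^{G\times\mathcal B}\to(\cC_\K)^{\mathcal A},\qquad
\Theta(\mu)_\alpha:=\sum_{g',\beta}\mu_{g',\beta}\,a_{\ell^\alpha f_{g'},\,\beta}.
\]
It suffices to show that $\Theta$ is injective, since then
\[
D^d\dim\cC_\K\ge|G|\,|\mathcal B|\ge|G|\,(D/4)^d/d!.
\]

Suppose $\Theta(\mu)=0$ and $\mu\ne0$. Choose $(g,\beta_0)$ with $\mu_{g,\beta_0}\ne0$ and $|\beta_0|$ minimal, and put
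\[
P(w):=\sum_{g',\beta}\mu_{g',\beta}\,w^\beta f_{g'}(g\varphi(w)).
\]
The constant term of $f_{g'}(g\varphi(w))$ is $1$ if $g'=g$ and $0$ otherwise. By minimality, the coefficient of $w^{\beta_0}$ in $P$ is $\mu_{g,\beta_0}$. So $P$ is nonzero in the ring $R_D:=\K[[w]]/(w_1^D,\dots,w_d^D)$, on which $\tau$ is well defined.

Let $s_i:=\ell_i(g\varphi(w))-\ell_i(g)$. These series have no constant term, and their linear parts $\ell_i(g\omega)$ are independent. Hence they generate $R_D$ as an algebra. Since $D$ is a power of two, $s_i^D=0$ in $R_D$. So the monomials $s^\alpha$ with $\alpha\in\mathcal A$ span $R_D$, and therefore so do the series $\ell^\alpha(g\varphi(w))$ with $\alpha\in\mathcal A$. But
\[
\tau\big(P\cdot\ell^\alpha(g\varphi(w))\big)=\Theta(\mu)_\alpha(g)=0\qquad\text{for all }\alpha\in\mathcal A.
\]
Thus $\tau(PP')=0$ for every $P'\in R_D$. Taking $P'=(w_1\cdots w_d)^{D-1}/w^{\beta_0}$ gives $\mu_{g,\beta_0}=0$, a contradiction.
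\end{proof}

\subsection{A Coset Expander in $\SL_6$}

Fix integers $m\ge3$ and $r\ge1$ and a power of two $p\ge240m$. Put
\[
Q=p^3,\qquad q=Q^m,\qquad\lambda=q^{-1/2},\qquad\F=\F_{q^r},\qquad G=\SL_6(\F).
\]
Choose $\theta\ne0$ with $\F=\F_q[\theta]$, and let $\theta_0=\theta_1=1$ and $\theta_2=\theta$. View the algebra $\Lambda$ of $6\times6$ matrices over $\F$ as consisting of $2\times2$ blocks indexed by $\mathbb Z_3\times\mathbb Z_3$. For $Y\in\F_q^{2\times2}$, let $B_j(Y)$ have the block $\theta_jY$ in position $(j,j+1)$ and zeros elsewhere. The spaces $V_j:=B_j(\F_q^{2\times2})$ satisfy $V_jV_j=0$, and their dimensions over $\F_Q$ add up to $d=12m$.

For each of the $q+1$ one-dimensional subspaces $\ell\subset\F_q^2$, fix $Y_\ell\in\F_q^{2\times2}$ whose kernel and image are both $\ell$. Since $Y_\ell^2=0$, the set
\[
U_\ell:=\Big\{1+\sum_jB_j(a_jY_\ell):(a_0,a_1,a_2)\in\F_q^3\Big\}
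\]
is a subgroup of $G$ isomorphic to $(\F_q^3,+)$. Make it an $\F_Q$-vector space by the rule
\[
\zeta\ast(a_0,a_1,a_2)=(\zeta a_0,\zeta^pa_1,\zeta^{p^2}a_2).
\]
Each one-dimensional subspace is a subgroup of the form $c_X(\F_Q)$ with $X$ null. Let $\cL$ be the collection of these subgroups over all $\ell$. Its size is
\[
t:=(q+1)\,\frac{q^3-1}{Q-1}.
\]

\begin{definition}
The constraints of the graph $H(p,m,r)$ are the elements of $G$. Its variables are the cosets $gL$ with $L\in\cL$, and adjacency is membership.
\end{definition}

\begin{theorem}\label{thm:base}
The graph $H(p,m,r)$ has arity $t$ and right degree $Q$. It is $(\lambda|G|,1-\gamma)$-expanding for $\gamma:=13\,Q^{1-m/2}$. It has a test code of dimension at least $\rho_m|G|$, where $\rho_m:=4^{-12m}/(12m)!$. The graph and the code can be computed in time $\poly(|G|)$.
\end{theorem}

For the expansion, let $G$ act on $\mathbb C^G$ by right translation. For $U\le G$, let $P_U$ be the average of this action over $U$, which is the orthogonal projection onto the $U$-invariant functions. Write $\|\cdot\|_0$ for the operator norm on the functions of mean zero.

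\begin{lemma}\label{lem:angle}
If $\ell\ne\ell'$, then $\|P_{U_\ell}P_{U_{\ell'}}\|_0\le24\lambda$.
\end{lemma}
\begin{proof}
After the same change of basis over $\F_q$ in each block, we may assume that $Y_\ell$ and $Y_{\ell'}$ are multiples of the matrix units $E_{12}$ and $E_{21}$. Index the six coordinates by $\mathbb Z_6$, so that $i$ lies in block $i\bmod3$ and comes first in its block when $i$ is even. Then $U_\ell=Z_0Z_2Z_4$ and $U_{\ell'}=Z_1Z_3Z_5$, where
\[
Z_i=\{z_i(a):a\in\F_q\},\qquad z_i(a)=1+a\,\theta_{i\bmod3}E_{i,i+1}.
\]
The groups $Z_i$ and $Z_j$ commute unless $j=i\pm1$.

\emph{The $Z_i$ generate $G$.} For $i\ne j$, let $S_{ij}$ be the additive group of all $a\in\F$ such that $1+aE_{ij}$ lies in the generated subgroup. Commutators give $S_{ij}S_{jl}\subseteq S_{il}$ for distinct $i,j,l$. Walking around the cycle from $i$ to $j$ shows that $S_{ij}\supseteq\F_q\pi_{ij}$, where $\pi_{ij}$ is the product of the factors $\theta_{n\bmod3}$ met on the way. For $l\notin\{i,j\}$ we have $\pi_{jl}\pi_{lj}=\theta^2$ and $S_{ij}S_{jl}S_{lj}\subseteq S_{ij}$. So $S_{ij}$ is closed under multiplication by $\theta^2$. In characteristic two, $\F_q[\theta^2]=\F$. Hence $S_{ij}=\F$, and these elementary matrices generate $G$.

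\emph{Adjacent pairs.} Write $P_i=P_{Z_i}$ and $\Delta_i=1-P_i$. The commutator of $z_i(a)$ and $z_{i+1}(a')$ depends only on $aa'$. These commutators form a copy of $(\F_q,+)$ that is central in $\langle Z_i,Z_{i+1}\rangle$. Decompose $\mathbb C^G$ according to the characters $\chi$ of this copy.

Where $\chi$ is trivial, $P_i$ and $P_{i+1}$ commute. Where $\chi$ is nontrivial,
\[
P_iz_{i+1}(a')P_i=\chi(aa')\,P_iz_{i+1}(a')P_i\qquad\text{for all }a\in\F_q,
\]
so this operator is zero for $a'\ne0$. There we get $P_iP_{i+1}P_i=P_i/q$, hence $\|P_iP_{i+1}\|\le\lambda$, and Fact~\ref{fact:gram} gives $\Delta_i+\Delta_{i+1}\succeq1-\lambda$.

On the whole space it follows that $\|P_iP_{i+1}-P_{i+1}P_i\|\le2\lambda$, and that the spectrum of $\Delta_i+\Delta_{i+1}$ lies in $\{0\}\cup[1-\lambda,2]$. The second statement gives $(\Delta_i+\Delta_{i+1})^2\succeq(1-\lambda)(\Delta_i+\Delta_{i+1})$, that is,
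\[
\Delta_i\Delta_{i+1}+\Delta_{i+1}\Delta_i\succeq-\lambda(\Delta_i+\Delta_{i+1}).
\]

\emph{Conclusion.} Let $\Delta=\sum_i\Delta_i$. A product of commuting projections is positive semidefinite, so $\Delta^2\succeq(1-2\lambda)\Delta$. The kernel of $\Delta$ consists of the constants, because the $Z_i$ generate $G$. Thus $\Delta\succeq1-2\lambda\ge1/2$ on the functions of mean zero.

Let $\Pi=P_{U_\ell}P_{U_{\ell'}}=(P_0P_2P_4)(P_1P_3P_5)$. For even $i$ we have $\Delta_i\Pi=0$. For odd $i$, the operator $\Delta_i$ annihilates $P_1P_3P_5$. Moving it past $P_0P_2P_4$ creates two commutators, so $\|\Delta_i\Pi\|\le4\lambda$. Hence $\|\Delta\Pi\|\le12\lambda$. Since $\Pi$ preserves mean zero, $\|\Pi\|_0\le24\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:base}]
The degrees are clear. By Fact~\ref{fact:gram} and Lemma~\ref{lem:angle}, the average $\overline P$ of the $q+1$ projections $P_{U_\ell}$ satisfies $\|\overline P\|_0\le\frac1{q+1}+24\lambda\le25\lambda$. For $|S|\le\lambda|G|$ this gives $\langle1_S,\overline P1_S\rangle\le26\lambda|S|$.

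Let $n_x=|\Gamma(x)\cap S|$. The subgroups of $\cL$ inside $U_\ell$ partition its non-identity elements, so
\begin{align*}
\sum_xn_x(n_x-1)&=\sum_\ell\sum_{g\in S}\big(|S\cap gU_\ell|-1\big)\\
&\le(q+1)(26\lambda q^3-1)|S|\le26\lambda Q\,t|S|.
\end{align*}
The last step uses $26\lambda\le1$. Therefore
\[
t|S|-|\Gamma(S)|=\sum_{x:\,n_x\ge1}(n_x-1)\le\tfrac12\sum_xn_x(n_x-1)\le13\lambda Q\,t|S|=\gamma t|S|.
\]

Every $c_X(\zeta)$ is unipotent and so lies in $G$. Also $p\ge20d$, so Theorem~\ref{thm:rate} applies. Let $\cC$ be the space of functions $G\to\F_Q$ that have degree less than $(Q-1)/2$ on every coset $gL$ with $L\in\cL$, parametrized as $g\,c_X(\zeta)$. It contains the code of Theorem~\ref{thm:rate}, so $\dim\cC\ge\rho_m|G|$. A product of two of its words has degree less than $Q-1$ on each coset, so $\cC$ is a test code by Fact~\ref{fact:sum}. It is the solution space of a linear system of size $\poly(|G|)$.
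\end{proof}

\section{Distinguisher for Graphs with a Test Code}

The following is the rank test of Hair and Sahai \cite{HS26}, stated for an arbitrary test code. We include a proof.

\begin{theorem}\label{thm:test}
Given a basis of a test code $\cC$ for $H$ of dimension $\kappa\ge3\eta M$, over a field of size $\poly(M)$, one obtains an $\eta$-test for $H$.
\end{theorem}
\begin{proof}
Reorder the constraints and choose a basis $a^{(1)},\dots,a^{(\kappa)}$ whose first $\kappa$ coordinates form the identity matrix. For $y\in\F_2^M$, define the $\kappa\times\kappa$ matrix
\[
\Phi(y)_{ij}:=\sum_vy_v\,a^{(i)}_va^{(j)}_v.
\]
The test accepts if $\rank\Phi(y)\le\kappa/3$.

The map $\Phi$ is additive, because the field has characteristic two. It vanishes on every column of $A_H$, and it sends unit vectors to matrices of rank at most one. So $\rank\Phi(A_Hx+e)\le\wt(e)$, and the test accepts whenever $\wt(e)\le\eta M$.

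Now let $y$ be uniform, and condition on $y_v$ for $v>\kappa$. Then $\Phi(y)$ is a fixed matrix plus $\mathrm{diag}(y_1,\dots,y_\kappa)$. Let $\Phi_j$ be its leading $j\times j$ block, and reveal $y_1,y_2,\dots$ in order. We claim that $\rank\Phi_j>\rank\Phi_{j-1}$ for at least one value of $y_j$.

Otherwise, for both values, the last column of $\Phi_j$ lies in the span of the first $j-1$ columns. Then the $j$th unit vector lies in that span. Deleting the last row therefore lowers the rank of those columns, so $\rank\Phi_j>\rank\Phi_{j-1}$ after all.

Hence $\rank\Phi(y)$ stochastically dominates $\mathsf{Bin}(\kappa,1/2)$. By Hoeffding's inequality, the test accepts with probability at most $\exp(-\kappa/18)\le\exp(-\eta M/6)$.
\end{proof}

\section{Putting the Test and Expansion Together}

The base graph has more variables than constraints. For the explicit results we reduce their number by composing with another expander. We take $m=3$, so that $\gamma=13Q^{-1/2}$ and $\rho_3=4^{-36}/36!>3\eta_0$.

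\begin{lemma}\label{lem:compose}
Let $M=|G|$, and let $H'$ be a $(T',1-\eps')$-expanding graph of left degree $k'$ with $M/Q$ left vertices and $N'$ right vertices. From $H(p,3,r)$ and $H'$ one can construct a graph of arity $tk'$, with $M$ constraints and $tN'$ variables, that is $(\min(T',\lambda M),1-\gamma-\eps')$-expanding and has an $\eta_0$-test.
\end{lemma}
\begin{proof}
For each $L\in\cL$ take a separate copy of $H'$, and identify its left side with $G/L$. The new variables are the right vertices of these copies. Join $g\in G$ to the $k'$ neighbors of $gL$ in the copy of $L$, for every $L$.

Let $|S|\le\min(T',\lambda M)$. For each $L$, the set $S$ meets at most $T'$ cosets of $L$, so these cosets expand in $H'$. Summing over $L$, the set $S$ has at least $(1-\eps')k'(1-\gamma)t|S|$ new neighbors. The neighborhood of each new variable is a disjoint union of cosets of a single $L$. Lemma~\ref{lem:ops}(1) and Theorem~\ref{thm:test} give the test.
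\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{main:linear}]
Fix $p$ so large that $\gamma\le\eps/2$, and let $r\to\infty$. Then $Q$, $t$ and $\lambda$ are constants. Apply Lemma~\ref{lem:compose} to the graph of Theorem~\ref{thm:crvw} with loss $\eps/2$ and $\beta=1/(Ct)$. The result has at most $M/C$ variables, and we may take $\delta=\min(\lambda,\delta'/Q)$.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{main:poly}]
Let $r=p\to\infty$. Then $p\le\log_2M$, so $Q$, $t$ and $1/\lambda$ are $(\log M)^{O(1)}$, and $\gamma=o(1)$. Let $N=\lceil M^{1/c}\rceil$. Apply Lemma~\ref{lem:compose} to the graph of Theorem~\ref{thm:guv} with $T=\lceil N^{1-\alpha}\rceil$ and loss $1/\log M$. The arity is $(\log N)^{O(1/\alpha)}$, and $T\le\min(\lambda M,M/Q)$ for large $M$. There are at most $N^{1-\alpha^2}(\log N)^{O(1/\alpha)}\le N$ variables, and we add isolated ones to reach $N$.
\end{proof}

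\subsection{The Setting of Small Arity}

We prove Main Theorem~\ref{main:all} in three steps. We split the constraints at random, pass to a cover without short cycles, and merge the variables at random. The first step uses the fact that $\gamma$ can be made a very small power of $1/Q$.

\begin{lemma}\label{lem:split}
For all $k\ge3$ and $\eps\in(0,1]$ there are constants $m$ and $p$ for which the following holds. Let $M_0=|G|$ be the number of constraints of $H(p,m,r)$. A randomized $\poly(M_0)$-time algorithm outputs, with probability $1-O(1/M_0)$, a graph of arity $k$ and right degree at most $Q$, with at most $tM_0$ constraints, together with a test code of dimension at least $\rho_mM_0/2$, such that
\[
|\Gamma(S)|\ge(k-1-\eps)|S|\qquad\text{whenever }|S|\le\lambda M_0.
\]
\end{lemma}
\begin{proof}
Take $m=2+\lceil4/\eps\rceil$, so that $(2\gamma)^\eps\le26/Q^2$. Then fix $p\ge240m$ so large that
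\[
\beta:=2k(4ek)^k\,Q\,(2\gamma)^\eps\le\rho_m/8.
\]
In particular $2\gamma<1$. Replace each variable of $H(p,m,r)$ by $k$ copies. The resulting graph $H_0$ has arity $n:=kt$, and its right degree, expansion and test code are unchanged.

Every set $\overline S$ of at most $\lambda M_0$ constraints of $H_0$ has an order in which each constraint shares at most $2\gamma n$ variables with the earlier ones. Indeed, by expansion at least $(1-2\gamma)n|\overline S|$ variables have a unique neighbor in $\overline S$. So some constraint shares at most $2\gamma n$ variables with the others; put it last and repeat. Fix such an order for each $\overline S$.

\emph{The splitting.} Replace each constraint $v$ by $t$ children $(v,1),\dots,(v,t)$, each with $k$ slots. Fill these $n$ slots with the variables of $v$ by a uniformly random bijection, independently for each $v$. Call a set $S$ of children \emph{bad} if it is connected, $|S|\le\lambda M_0$ and $|\Gamma(S)|<(k-1-\eps)|S|$. We claim that
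\begin{equation}\label{eq:bad}
\mathbb E\big[\text{number of bad sets of size }s\big]\le M_0\beta^s.
\end{equation}

A \emph{candidate} is a set $S$ of $s$ children with a filling of its $ks$ slots, injective within each parent, that would make $S$ bad. Since $n(n-1)\cdots(n-j+1)\ge(n/e)^j$ for $j\le n$, each candidate occurs with probability at most $(e/n)^{ks}$.

View a candidate as a connected bipartite graph whose edges are its slots. Let $\overline S$ be its set of parents. For each variable, mark the slot holding it whose parent comes first in the order of $\overline S$. Each variable lies on exactly one marked edge, so the marked edges form a forest. Extend this forest to a spanning tree. The number of edges outside the tree is
\[
\nu=ks-\big(s+|\Gamma(S)|-1\big)>\eps s+1.
\]
Each such edge is unmarked, so its variable is shared with an earlier parent.

We specify the candidate by the following data.
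\begin{itemize}
\item A root in $S$: at most $M_0n$ choices.
\item The shape of the tree, as a rooted plane tree with at most $ks$ edges, and a slot number in $[k]$ for each edge: at most $(4k)^{ks}$ choices. The shape determines $\nu$.
\item The other $ks-\nu$ vertices, going down from the root. A variable has at most $n$ choices, and a member of $S$ has at most $Qn$. In total there are at most $Q^sn^{ks-\nu}$ choices.
\item The contents of the $\nu$ remaining slots. By now $\overline S$ and $\Gamma(S)$ are known. The first slot has at most $|\Gamma(S)|\le ks$ choices, and each of the others has at most $2\gamma n$.
\end{itemize}
When we multiply by $(e/n)^{ks}$, the powers of $n$ cancel. What remains is at most $M_0(4ek)^{ks}Q^s\cdot ks\cdot(2\gamma)^{\eps s}\le M_0\beta^s$. This proves \eqref{eq:bad}.

\emph{Removing the bad sets.} List all bad sets of size at most $2\log_2M_0$, which takes polynomial time by Fact~\ref{fact:connected}. Form a set $B$ by taking one parent of each. By \eqref{eq:bad} and Markov's inequality, $|B|\le4\beta M_0\le\rho_mM_0/2$ with probability at least $1/2$. Resample until this happens, at most $M_0$ times. By \eqref{eq:bad} again, the accepted sample has a larger bad set with probability $O(1/M_0)$.

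Delete all children of $B$. With probability $1-O(1/M_0)$ no bad set remains, and the expansion bound follows by summing over components. Lemma~\ref{lem:ops}(3), followed by Lemma~\ref{lem:ops}(2) for the parent map, gives the test code.
\end{proof}

\begin{lemma}\label{lem:cover}
Let $H_1$ have arity $k$ and right degree at most $Q$, and suppose $|\Gamma(S)|\ge(k-1-\eps/2)|S|$ whenever $|S|\le T_0$. Then one can construct in polynomial time a cover $H_2$ of $H_1$, whose number of sheets depends only on $k$, $Q$ and $\eps$, in which
\[
|\Gamma(S)|\ge(k-1-\eps)|S|+\comp(S)\qquad\text{whenever }|S|\le T_0.
\]
\end{lemma}
\begin{proof}
Color the edges of $H_1$ greedily with $k+Q$ colors, so that edges with a common endpoint have different colors. Free groups are residually finite. So there is a finite group $\Sigma$ with elements $\sigma_1,\dots,\sigma_{k+Q}$ that satisfy no nonempty reduced relation of length at most $4/\eps$. The vertices of $H_2$ are the pairs of a vertex of $H_1$ and an element of $\Sigma$. For each edge $(v,x)$ of color $i$ and each $\sigma\in\Sigma$, join $(v,\sigma)$ to $(x,\sigma\sigma_i)$. A cycle in $H_2$ spells a reduced relation, so it contains more than $2/\eps$ constraints.

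Let $|S|\le T_0$, and let $S_j$ be the set of constraints of $H_1$ with at least $j$ lifts in $S$. A variable in $\Gamma(S_j)$ has at least $j$ lifts in $\Gamma(S)$. Hence
\[
|\Gamma(S)|\ge\sum_j|\Gamma(S_j)|\ge(k-1-\eps/2)|S|.
\]
It is enough to prove the lemma for connected $S$. If $S\cup\Gamma(S)$ induces a tree, then $|\Gamma(S)|=(k-1)|S|+1$. Otherwise $|S|>2/\eps$, and the display gives $|\Gamma(S)|\ge(k-1-\eps)|S|+1$.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{main:all}]
We may assume $\eps\le1$. Apply Lemma~\ref{lem:split} with $\eps/2$, and then Lemma~\ref{lem:cover}, for the largest $r$ such that $tM_0|\Sigma|\le M$. Consecutive values of $M_0$ have bounded ratio, so $M_0=\Theta(M)$. Add constraints, each on $k$ fresh variables, until there are exactly $M$.

With probability $1-O(1/M)$ we now have a graph $H_2$ of arity $k$ and right degree at most $Q$, in which
\begin{equation}\label{eq:comp}
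|\Gamma(S)|\ge(k-1-\eps)|S|+\comp(S)\qquad\text{whenever }|S|\le\delta_0M.
\end{equation}
By Lemma~\ref{lem:ops}, it has a test code of dimension at least $3\eta M$. The constants $\delta_0$ and $\eta$ depend only on $k$ and $\eps$.

\emph{Merging variables.} Color the variables of $H_2$ greedily with $\chi=kQ$ colors, so that the variables of each constraint have distinct colors. Divide $[N]$ into $\chi$ parts, each of size at least $N/(2\chi)$. Map each variable, independently and uniformly, into the part of its color, and identify variables with the same image. The resulting graph $H$ has arity $k$, with $M$ constraints and $N$ variables. By Lemma~\ref{lem:ops}(1) and Theorem~\ref{thm:test}, it has an $\eta$-test.

Take $\delta\le\min(\delta_0,1/(2\chi k))$. Let $S$ have size $s\le T$ and $j$ components in $H_2$. Reveal the images of its at most $ks$ variables one by one. Each repeats an earlier image with conditional probability at most $2\chi ks/N\le1$. By \eqref{eq:comp}, if $S$ has fewer than $(k-1-b-\eps)s$ neighbors in $H$, then there are more than $bs+j$ repetitions. This has probability at most
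\[
2^{ks}\,(2\chi ks/N)^{bs+j}.
\]
To count such sets, choose one constraint in each component, then the sizes of the components, and then use Fact~\ref{fact:connected}. Their number is at most
\[
(eM/j)^j\,2^s\,(ekQ)^s\le(M/s)^j\,(2e^2kQ)^s,
\]
since $(es/j)^j\le e^s$.

We multiply the two bounds, use $(2\chi kM/N)^j\le(2\chi kM/N)^s$, and sum over $j\le s$. The probability that some set of size $s$ fails is then at most
\[
\Big(C_1\,\frac MN\Big(\frac sN\Big)^b\Big)^s=\Big(C_1\delta^b\Big(\frac sT\Big)^b\Big)^s,
\]
where $C_1$ depends only on $k$ and $\eps$. Decrease $\delta$ so that $C_1\delta^b\le1/2$. The total failure probability is at most
\[
O(1/M)+\sum_{s\le T}2^{-s}(s/T)^b=O(1/M+T^{-b}).
\]
Since $T\le M$, this tends to zero as $T\to\infty$.
\end{proof}

\end{document}
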